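\documentclass[12pt]{amsart}
\usepackage{times,amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newtheorem*{tha1}{Theorem A1}
\newtheorem*{tha2}{Theorem A2}
\newtheorem*{thb}{Theorem B}
\newtheorem*{thc}{Theorem C}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}

\begin{document}

\title[Optimal loss of regularity]{Optimal loss of regularity for the cohomological equation \\ on every translation surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Cohomological equation, translation flows, invariant distributions, Hodge norm, Lyapunov regularity}

\maketitle
\tableofcontents

\section{Introduction}

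We determine how many derivatives are lost in solving the cohomological equation for translation flows. On \emph{every} translation surface, in almost every direction, the loss is $1+\epsilon$ at all real Sobolev orders, and it is not $1$. Solutions of positive order are moreover H\"older, with the same loss. This applies in particular to billiards in rational polygons. In \cite{F07} Forni obtained the loss $3+\epsilon$ for an arbitrary surface. He obtained the loss $1+\epsilon$ for almost all surfaces with respect to suitable invariant measures without zero Kontsevich--Zorich exponents.

We then refine the result in two ways. At integer orders we replace $\epsilon$ by a necessary and sufficient condition of Khinchin type. Among the directions which satisfy a Roth condition on saddle connections, we identify exactly those in which the loss is $1+\epsilon$.

Solvability with finite loss, under finitely many distributional conditions, was discovered by Forni \cite{F97}. Marmi, Moussa and Yoccoz \cite{MMY} treated interval exchanges of Roth type by renormalization. In that theory data of class $C^{k+BV}$ have solutions of class $C^{k-1}$; see \cite{FMM}, \cite{MUY} for extensions. Chaika and Eskin \cite{CE} proved that the Oseledets theorem holds on every surface in almost every direction, and deduced that \cite{MMY} applies there. When no exponent vanishes, Marmi and Yoccoz \cite{MY} showed that data of class $C^s$, $s>1$, have solutions with some positive H\"older exponent. Fr\k{a}czek and Kim \cite{FK} found the optimal H\"older regularity under a condition of full measure in the space of all interval exchanges. Faure, Gou\"ezel and Lanneau \cite{FGL} obtained the loss $1+\epsilon$ in pseudo-Anosov directions. To our knowledge, the loss $1+\epsilon$ at all orders was not known for an arbitrary surface, in either the Sobolev or the H\"older scale.

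\smallskip
Let $q$ be an orientable holomorphic quadratic differential of area one on a closed Riemann surface $M$ of genus $g\geq1$. Let $\Sigma$ be its set of zeros, or one marked point if $g=1$. Let $\{S_q,T_q\}$ be the frame of horizontal and vertical unit vector fields on $M\setminus\Sigma$, and put
$$
S_\theta:=\cos\theta\,S_q+\sin\theta\,T_q,\qquad T_\theta:=S_{\theta+\pi/2}.
$$
We use the weighted Sobolev spaces $H^s_q(M)$ of \cite{F07}, with norms $|\cdot|_s$, and their dense subspace $\Omega$ of test functions. Both are recalled in \S\ref{ss:def}. The obstructions to solving $S_\theta u=f$ for $f\in H^s_q(M)$ are the invariant distributions
$$
\I^s_{q,\theta}(M):=\{\D\in H^{-s}_q(M)\mid S_\theta\D=0\}.
$$
For $r=k+\sigma$, with $k\in\N=\{0,1,\dots\}$ and $0\leq\sigma<1$, let $C^r_q(M)$ be the space of functions whose derivatives $S_q^iT_q^ju$, $i+j\leq k$, extend continuously to $M$ and are $\sigma$-H\"older for the flat metric. In \S\ref{ss:ae} we prove the following.

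\begin{tha1}
For every $q$ there is a set of full measure of directions $\theta$ such that, for all $s\in\R$, the space $\I^s_{q,\theta}(M)$ has finite dimension and the following holds.
\begin{enumerate}
\item Let $r<s-1$. If $f\in H^s_q(M)$ is annihilated by $\I^s_{q,\theta}(M)$, then $S_\theta u=f$ has a solution $u\in H^r_q(M)$ with
$$|u|_r\leq C_{r,s}(\theta)\,|f|_s.$$
\item If $0\leq r<s-1$, this solution lies in $C^r_q(M)$ and
$$\|u\|_{C^r_q(M)}\leq C_{r,s}(\theta)\,|f|_s.$$
\item Some $f\in H^s_q(M)$ annihilated by $\I^s_{q,\theta}(M)$ admits no solution in $H^{s-1}_q(M)$.
\end{enumerate}
\end{tha1}

This contains both Theorem A1 and Theorem B1 of \cite{F07}. The description of the obstructions in Theorem B2 of that paper also extends to all surfaces. Let
$$
1=\lambda_1>\lambda_2\geq\dots\geq\lambda_{2g-1}>\lambda_{2g}=-1
$$
be the Kontsevich--Zorich exponents of the $SL(2,\R)$-orbit closure of $q$. Some of them may vanish.

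\begin{tha2}
For every $q$ and almost every $\theta$ there are invariant distributions $\D_2,\dots,\D_{2g-1}$ with the following property. For each $s\geq0$, the area and the distributions
$$
T_\theta^j\D_i,\qquad 2\leq i\leq 2g-1,\quad j\in\N,\quad j+1-\lambda_i\leq s,
$$
form a basis of $\bigcap_{s'>s}\I^{s'}_{q,\theta}(M)$. In particular the Sobolev order of $T^j_\theta\D_i$ is $j+1-\lambda_i$.
\end{tha2}

To measure the gap between (1) and (3) in Theorem A1, let $\Lambda:=(I-\Delta^F_q)^{1/2}$, where $\Delta_q^F\leq 0$ is the Friedrichs Laplacian of the flat metric. For a positive function $\psi$ on $[1,\infty)$ and $k\in\N$, put
$$
|v|_{k,\psi}^2:=\sum_{i+j\leq k}|\psi(\Lambda)S_q^iT_q^jv|_0^2 .
$$
The next theorem is proved in \S\S\ref{ss:res}--\ref{ss:cyl}.

\begin{thb}
Let $\psi:[1,\infty)\to[1,\infty)$ be non-decreasing, with $\psi(x)/x$ non-increasing. For any $q$ and any $k\in\N$, consider the estimate
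\begin{equation}\label{eq:B}
|v|_{k,1/\psi}\leq C(\theta)\,|S_\theta v|_{k+1,\psi}\quad\text{for all $v\in\Omega$ of zero average.}
\end{equation}
It holds for almost every $\theta$ if
\begin{equation}\label{eq:int}
\int_1^\infty\frac{dx}{x\,\psi(x)^2}<\infty,
\end{equation}
and it fails for almost every $\theta$ otherwise.
\end{thb}

By the Hahn--Banach theorem, \eqref{eq:B} solves the cohomological equation between the corresponding completions of $\Omega$, for data annihilated by the continuous invariant functionals. For $\psi(x)=(1+\log x)^\beta$, $0\le\beta\leq1$, the condition is $\beta>1/2$. So the total loss is one derivative and $1+\epsilon$ logarithms, and one logarithm is not enough.

\smallskip
We turn to individual directions. Let $q_t$, $t\geq0$, be the Teichm\"uller ray obtained by contracting the direction $\theta$ by $e^{-t}$ and expanding the orthogonal direction by $e^t$. Let $\delta(t)$ be the length of the shortest saddle connection of $q_t$. We say that $\theta$
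\begin{itemize}
\item is a \emph{Roth direction} if $\log\delta(t)=o(t)$;
\item is \emph{regular} if the Kontsevich--Zorich cocycle along the ray is regular in Lyapunov's sense, that is, its $2g$ upper exponents add up to zero (\S\ref{ss:KZ});
\item has \emph{optimal loss} if, for all $s>1$ and $r<s-1$, the space $\I^s_{q,\theta}(M)$ has finite dimension and every $f\in H^s_q(M)$ annihilated by it admits a solution in $H^r_q(M)$.
\end{itemize}
The first condition is purely Diophantine. Unlike the Roth type condition of \cite{MMY}, it includes no spectral gap and no coherence. The introduction of \cite{F07} points out that the conditions used in this subject always include some form of Oseledets regularity. We show in \S\ref{ss:roth} that for the optimal loss this cannot be avoided.

\begin{thc}
On any translation surface, a Roth direction has optimal loss if and only if it is regular. On a Veech surface, a direction has optimal loss if and only if it is a regular Roth direction. There is a Veech surface of genus two with a direction which satisfies $\inf_{t\geq0}\delta(t)>0$ and does not have optimal loss.
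\end{thc}

We do not prove an analogue of Theorem B at fractional orders. Outside the case of Veech surfaces, we do not decide which non-Roth directions have optimal loss.

\smallskip
The proof of the generic theorem in \cite{F07} uses hyperbolicity, and also recurrence to sets which are only known to be measurable. We argue differently, by projecting the form $f\,dx$ orthogonally onto the exact forms in the metric of $q_t$. The co-exact part of the error is controlled by the Poincar\'e inequality. The harmonic part is controlled by Lyapunov regularity, after a finite dimensional correction in the spirit of \cite{MMY}. The primitives then converge to a solution as $t\to\infty$. The argument concerns one ray at a time, so \cite{CE} can be applied to it.

Two further ideas are due to Forni: the cohomology class of an invariant distribution, with its exact sequence \cite{F02}, and the unitary operator of \cite{F97}. Theorem B comes from combining the latter with the Birman--Entina theorem of scattering theory. It does not use \cite{CE}.

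\section{Weighted Sobolev spaces}

\subsection{Definitions}\label{ss:def}
Fix $\theta$ and write $S=S_\theta$, $T=T_\theta$. Let $(x,y)$ be local flat coordinates with $S=\partial_x$ and $T=\partial_y$. We drop $q$, $\theta$ and $M$ from the notation for function spaces. Functions are complex valued and are integrated against the flat area. Distributions are paired with them bilinearly.

Near a point $p\in\Sigma$ of cone angle $2\pi m$, the flat coordinates define an $m$-fold branched covering $\pi_p$ of a planar disc. Let $\Omega$ be the space of smooth functions on $M\setminus\Sigma$ which, near each $p\in\Sigma$, are pull-backs under $\pi_p$ of smooth functions. The fields $S$ and $T$ preserve $\Omega$ and commute on it.

We use the following standard facts (see \cite{F97} and \cite[\S2]{F07}). The space $H^1$ of all $f\in L^2$ with $Sf,Tf\in L^2$ on $M\setminus\Sigma$ is the usual first Sobolev space of the compact surface $M$. It contains $C_0^\infty(M\setminus\Sigma)$ as a dense subspace, and $S$, $T$ are antisymmetric on it. It equals the domain $D(\Lambda)$, and the $n$-th eigenvalue of $\Lambda$ is comparable to $\sqrt n$.

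For $s=k+\sigma$, with $k\in\N$ and $0\leq\sigma<1$, let $H^s$ be the space of functions whose weak derivatives of order at most $k$ on $M\setminus\Sigma$ lie in $D(\Lambda^\sigma)$, with the norm
$$
|f|_s^2:=\sum_{i+j\leq k}|\Lambda^\sigma S^iT^jf|_0^2 .
$$
Changing $\theta$ gives an equivalent norm. We show below that $\Omega$ is dense in $H^s$, so $H^s$ is the space defined by completion in \cite{F07}. Let $H^{-s}$ be its dual.

The operators $S,T:H^s\to H^{s-1}$ are bounded for all real $s$. This holds by definition for $s\geq1$, by transposition for $s\leq 0$, and by interpolation in between. It is also immediate that
\begin{equation}\label{eq:interp}
|f|_{k+\sigma}\leq C\,|f|_k^{1-\sigma}|f|_{k+1}^\sigma,
\end{equation}
and that $u\in H^{s+1}$ whenever $s\geq0$, $u\in H^1$ and $Su,Tu\in H^s$. The equation $Su=f$ means that $u(Sv)=-f(v)$ for all $v\in\Omega$.

\subsection{Analysis at the cone points}

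\begin{lemma}\label{lem:local}
The space $\Omega$ is dense in $H^s$ for all $s\geq0$. There are linear operators $P$ and $Q$, bounded from $H^s$ to $H^{s+1}$ for all $s\geq0$, such that
\begin{equation}\label{eq:div}
f=\int f+S\,Pf+T\,Qf .
\end{equation}
\end{lemma}

\begin{proof}
By a partition of unity in $\Omega$ we may assume that $f$ is supported in a small disc, which is either flat or centred at some $p\in\Sigma$. For \eqref{eq:div} we first subtract the average of $f$. We then make each piece have zero average, by transferring mass between overlapping discs with fixed bump functions.

On a planar disc both statements are classical. Indeed Bogovski\u{\i}'s operator is a right inverse of the divergence on compactly supported functions of zero average. It preserves compactness of the support in the disc, and it gains one derivative in every Sobolev space \cite{CM}. By the splitting just described, such an operator exists for functions supported in a fixed compact subset of any connected translation surface without singular points.

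Suppose now that the disc is centred at $p\in\Sigma$. The deck transformations of $\pi_p$ are isometries which commute with $S$ and $T$. Averaging over them gives $f=\pi_p^*F+f'$, where $f'$ is \emph{balanced}, meaning that its sum over each fibre is zero. The splitting is bounded in $H^s$, and $|\pi_p^*F|_s$ is equivalent to the norm of $F$ in $H^s(\R^2)$. These two facts are clear for $s=0,1$. They follow for $0<s<1$ by interpolation, and for all $s$ by differentiation. So it remains to treat $f'$.

Regard the disc as part of an infinite cone with radial coordinate $\rho$. Let $\mathcal A=\{1/2<\rho<2\}$ and put $f_j(z):=f'(2^{-j}z)$ for $z\in\mathcal A$. Only indices $j\geq j_0$ occur. Choose $\eta\in C^\infty_0(1/2,2)$ with $\sum_{j\in\mathbb Z}\eta(2^j\rho)=1$. We claim that for balanced functions
\begin{equation}\label{eq:dyadic}
|f'|_s^2\asymp\sum_j2^{2j(s-1)}\|f_j\|^2_{H^s(\mathcal A)} .
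\end{equation}
For $s=0$ this is a change of variables. For $s=1$ it follows from the Poincar\'e inequality on $\mathcal A$, since each $f_j$ has zero average. The map $f'\mapsto(f_j)$ has a left inverse, given by gluing with the functions $\eta(2^j\rho)$, and this inverse is bounded for $s=0$ and $s=1$. Interpolation gives \eqref{eq:dyadic} for $0<s<1$. Derivatives of balanced functions are balanced. So, by the Poincar\'e inequality again, $\|f_j\|_{H^{k+\sigma}(\mathcal A)}$ is equivalent to the sum of the $H^\sigma(\mathcal A)$ norms of the derivatives of order exactly $k$. Applying the case $s=\sigma$ to the derivatives of $f'$ proves the claim.

By \eqref{eq:dyadic} the series $\sum_j\eta(2^j\rho)f'$ converges to $f'$ in $H^s$. Its terms are supported away from $p$ and can be mollified. This proves density.

Each function $\eta(\rho)f_j$ has zero average and is supported in a fixed compact subset of $\mathcal A$. Hence it is the divergence of a compactly supported field $V_j$, linear in $f_j$, with $\|V_j\|_{H^{s+1}(\mathcal A)}\leq C_s\|f_j\|_{H^s(\mathcal A)}$. Subtracting the fibre average, we may assume that the components of $V_j$ are balanced. The field $\sum_j2^{-j}V_j(2^jz)$ has divergence $f'$. By \eqref{eq:dyadic} its $H^{s+1}$ norm is at most $C_s|f'|_s$.
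\end{proof}

We write $1$-forms as $\alpha=\alpha_S\,dx+\alpha_T\,dy$. Since $C_0^\infty(M\setminus\Sigma)$ is dense in $H^1$, a form with $L^2$ components is closed on $M$ if and only if $T\alpha_S=S\alpha_T$ on $M\setminus\Sigma$. It then has a class $[\alpha]\in H^1(M,\C)$, which vanishes if and only if $\alpha=du$ with $u\in H^1$. Every class has a smooth representative which vanishes near $\Sigma$. The intersection form is $[\alpha]\wedge[\beta]:=\int\alpha\wedge\beta$.

\section{The cohomological equation}

\subsection{Coboundaries}
For $r,s\in\R$ let
$$
\K^{s,r}:=\{f\in H^s\mid f=Su\text{ for some }u\in H^r\}.
$$
The first lemma reduces all estimates to a statement about algebraic codimension.

\begin{lemma}\label{lem:soft}
Suppose that $\K^{s,r}$ has finite codimension in $H^s$. Then every $f\in H^s$ annihilated by $\I^s$ admits a solution with $|u|_r\leq C|f|_s$. If also $\dim\I^{-r}<\infty$, then
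\begin{equation}\label{eq:apriori}
|v|_r\leq C\,(|Sv|_s+|v|_{r-1})\quad\text{for all }v\in\Omega.
\end{equation}
\end{lemma}

\begin{proof}
The space $\K^{s,r}$ is the image of the Hilbert space $\{(u,f)\in H^r\times H^s\mid Su=f\}$ under a bounded map. Having finite codimension, it is closed, and the open mapping theorem gives the bound. It contains the closure of $S\Omega$ in $H^s$, which is the annihilator of $\I^s$ by the Hahn--Banach theorem.

Given $v\in\Omega$, choose $u$ with $Su=Sv$ and $|u|_r\leq C|Sv|_s$. Then $v-u\in\I^{-r}$. On that space the norms $|\cdot|_r$ and $|\cdot|_{r-1}$ are equivalent, and \eqref{eq:apriori} follows.
\end{proof}

\begin{lemma}\label{lem:shift}
If $\K^{s,r}$ has finite codimension whenever $1<s<2$ and $r<s-1$, then it has finite codimension whenever $s>0$ and $r<s-1$.
\end{lemma}

\begin{proof}
Suppose that $0\leq r<s-1$ and that $\K^{s,r}$ has finite codimension. The functions $f\in H^{s+1}$ with $Tf\in\K^{s,r}$ form a subspace of finite codimension. On it choose $w\in H^r$, linearly in $f$, with $Sw=Tf$. The form $f\,dx+w\,dy$ is closed. Under at most $2g$ further linear conditions on $f$ it equals $du$. Then $Su=f$ and $u\in H^{r+1}$. So $\K^{s+1,r+1}$ has finite codimension.

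Since $\K^{s,r}$ grows as $r$ decreases, induction covers all non-integer $s>1$. Integers $s\geq 2$ follow from $\K^{s,r}=\K^{s',r}\cap H^s$, where $r+1<s'<s$.

Finally let $0<s\leq1$ and $r<s-1$. Under finitely many conditions, $f\in H^s$ has zero average and $Qf=Sw$ with $w\in H^{r+1}$. By \eqref{eq:div}, $u=Pf+Tw\in H^r$ solves $Su=f$.
\end{proof}

\subsection{Invariant distributions}
This subsection is a version of the theory of basic currents in \cite[\S\S6--7]{F02} and \cite[\S3]{F07}. Let $\I:=\bigcup_s\I^s$. If $\alpha=dv$ has components in $\Omega$, then $v\in\Omega$, so $\D(\alpha_S)=0$ for all $\D\in\I$. Hence each $\D\in\I$ has a unique class $[\D]\in H^1(M,\C)$ such that
\begin{equation}\label{eq:class}
\D(\alpha_S)=[\alpha]\wedge[\D]
\end{equation}
for all closed $\alpha$ with components in $\Omega$. If $\D\in\I^s$ with $s\geq0$, then \eqref{eq:class} also holds for closed forms with components in $H^s$. Indeed, such a form differs from one with components in $\Omega$ by $dv$ with $v\in H^{s+1}$, and $\Omega$ is dense in $H^{s+1}$.

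The operator $T$ maps $\I^s$ into $\I^{s+1}$. We identify the area with the constant function $1$. From \eqref{eq:class} and $T\alpha_S=S\alpha_T$ we get
\begin{equation}\label{eq:classes}
[1]=[dy],\qquad [dy]\wedge[\D]=0,\qquad [T\D]=0 .
\end{equation}

\begin{lemma}\label{lem:exact}
The kernel of $T$ on $\I$ consists of the constants. If $s\geq1$, $\D\in\I^s$ and $[\D]=0$, then $\D':=-\D\circ Q$ lies in $\I^{s-1}$ and $T\D'=\D$. If there is no saddle connection in the direction $\theta$, every $\I^s$ has finite dimension.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{eq:div}. For the second, $\D'$ is bounded on $H^{s-1}$. For $v\in\Omega$, formula \eqref{eq:div} applied to $Sv$ and to $Tv$ shows that the forms
$$
QSv\,dx+(v-PSv)\,dy,\qquad (QTv-v)\,dx-PTv\,dy
$$
are closed. So \eqref{eq:class} gives $\D'(Sv)=0$ and $\D'(Tv)=-\D(v)$, as required.

It follows that $\dim\I^k\leq 2g+\dim\I^{k-1}$ for $k\geq1$. A flow without saddle connections is minimal and has finitely many ergodic probability measures \cite{Ka}. In that case the space $\I^0$ of invariant $L^2$ functions has finite dimension.
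\end{proof}

\subsection{Resolvent estimates}\label{ss:res}
We quote two classical results.

\emph{The Birman--Entina theorem} (\cite{BE}, \cite[\S6.1]{Ya}). If $A$ is self-adjoint and $G$ is Hilbert--Schmidt, then $G(A-\lambda-i\epsilon)^{-1}G^*$ converges in Hilbert--Schmidt norm as $\epsilon\to0^+$, for almost every real $\lambda$. By a Cayley transform, this has the following consequence for a unitary operator $U$ on a separable space. For almost every $\zeta$ on the unit circle, $G(U-z)^{-1}G^*$ stays bounded as $z\to\zeta$ along some non-tangential path.

\emph{Peetre's interpolation theorem} \cite{Pe}. Let $\psi$ be as in Theorem B. An operator which is bounded on $L^2$ and on $D(\Lambda)$ is bounded on $D(\psi(\Lambda))$.

\begin{proof}[Proof of Theorem B, convergent case]
Let $G:=\Lambda^{-1}\psi(\Lambda)^{-1}$. The $n$-th eigenvalue of $\Lambda$ is comparable to $\sqrt n$, so \eqref{eq:int} says that $G$ is Hilbert--Schmidt.

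The operators $\Lambda^{-1}S$, $\Lambda^{-1}T$, $\Lambda P$ and $\Lambda Q$ are bounded on $L^2$ and on $H^1$. For the last two we use the continuous inclusion $H^2\subset D(\Lambda^2)$. Also $\Lambda f=\Lambda^{-1}(f-S^2f-T^2f)$ on $\Omega$. So Peetre's theorem gives, for $f\in\Omega$,
\begin{gather}
|G^{-1}f|_0\leq C|f|_{1,\psi},\label{eq:G1}\\
|G^{-1}Pf|_0+|G^{-1}Qf|_0\leq C|\psi(\Lambda)f|_0 .\label{eq:G2}
\end{gather}

Let $\partial^\pm:=S_q\pm iT_q$ on $H^1$. By \cite[Prop.~3.2]{F97} we have $|\partial^+v|_0=|\partial^-v|_0$, and both ranges are closed of codimension $g$ in $L^2$. Hence there is a unitary operator $U$ on $L^2$, independent of $\theta$, with $U\partial^+=\partial^-$. With $\zeta=-e^{-2i\theta}$ we have
$$
2e^{-i\theta}S_\theta v=(U-\zeta)\,\partial^+v .
$$
For almost every $\theta$, the point $\zeta$ is not an eigenvalue of $U$ and the Birman--Entina bound holds at $\zeta$. By the spectral theorem, $(U-z)^{-1}(U-\zeta)$ then tends strongly to the identity as $z\to\zeta$ non-tangentially. For $v\in\Omega$, by \eqref{eq:G1},
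$$
|G\partial^+v|_0\leq2\limsup_{z\to\zeta}\|G(U-z)^{-1}G\|\;|G^{-1}Sv|_0\leq C(\theta)\,|Sv|_{1,\psi}.
$$
Since $\partial^+=e^{i\theta}(S+iT)$, the same bound holds for $|GSv|_0+|GTv|_0$.

If $v$ has zero average and $f\in\Omega$, then \eqref{eq:div} and \eqref{eq:G2} give
$$
\Bigl|\int vf\Bigr|=\Bigl|\int (Sv\cdot Pf+Tv\cdot Qf)\Bigr|\leq C(\theta)\,|Sv|_{1,\psi}\,|\psi(\Lambda)f|_0 .
$$
As $\Omega$ is dense in $D(\psi(\Lambda))$, this is \eqref{eq:B} for $k=0$. The general case follows by applying it to the derivatives of $v$, which lie in $\Omega$ and have zero average.
\end{proof}

\subsection{Cylinders}\label{ss:cyl}
Lower bounds on the loss come from flat cylinders which are almost parallel to the flow.

\begin{lemma}\label{lem:cyl}
Consider a cylinder of width $w$ whose closed geodesics have direction $\theta'$, and let $N\geq\max(1,1/w)$. The following hold with constants $c,N_0>0$ independent of the cylinder and of $N$.
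\begin{enumerate}
\item If \eqref{eq:apriori} holds and $N\geq N_0$, then $|\sin(\theta-\theta')|\,N^{s-r+1}\geq c$.
\item If \eqref{eq:B} holds, then $|\sin(\theta-\theta')|\,N^2\psi(N)^2\geq c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a large integer $K$, and let $\varphi$ be the $K$-th derivative of a non-zero real function in $C_0^\infty(0,1)$. Let $y'\in(0,w)$ be the transverse coordinate on the cylinder. Let $v\in\Omega$ be the multiple of $\varphi(Ny')$ with $|v|_0=1$, extended by zero. Then $Sv=\sin(\theta-\theta')\,\partial_{y'}v$.

For $|a|\leq K$ we have $|v|_a\leq CN^a$ and $|\partial_{y'}v|_a\leq CN^{a+1}$. For $a\geq0$ this follows from \eqref{eq:interp}. For $a<0$ it follows by writing $v$ as a derivative of order $K$. Since $1\leq|v|_a|v|_{-a}$, also $|v|_a\geq N^a/C$. Substitution in \eqref{eq:apriori} gives (1).

Put $v_j:=\partial_{y'}^jv$, so that $|v_j|_0\asymp N^j$. Since $\psi(x)\leq\psi(N)(1+x/N)$, we have $|\psi(\Lambda)v_j|_0\leq C_jN^j\psi(N)$. The Cauchy--Schwarz inequality then gives $|\psi(\Lambda)^{-1}v_k|_0\geq cN^k/\psi(N)$. Substitution in \eqref{eq:B} gives (2).
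\end{proof}

We need the following Khinchin theorem of Marchese, Trevi\~no and Weil \cite[Theorems 1.7 and 1.9]{MTW}, which builds on work of Vorobets and Chaika. In genus one it is Khinchin's theorem.

\begin{theorem}[\cite{MTW}]\label{thm:khinchin}
For every $q$ there is $a\in(0,1)$ with the following property. Let $\phi>0$ be such that $x\phi(x)$ is decreasing and $\sum n\phi(n)=\infty$. Then for almost every $\theta$ there are cylinders of area at least $a$ and arbitrarily large circumference $\ell$, whose directions satisfy $|\sin(\theta-\theta')|\leq\phi(\ell)$.
\end{theorem}

\begin{proof}[Proof of Theorem B, divergent case]
Apply Theorem \ref{thm:khinchin} to the functions $\phi(x)=(jx^2\psi(x)^2)^{-1}$, $j=1,2,\dots$. The cylinders have width at least $a/\ell$, so we may take $N=\ell/a$. Note that $\psi(N)\leq\psi(\ell)/a$. For almost every $\theta$ we obtain a sequence of cylinders along which
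\begin{equation}\label{eq:goodcyl}
N\to\infty,\qquad|\sin(\theta-\theta')|\,N^2\psi(N)^2\to0 .
\end{equation}
By Lemma \ref{lem:cyl}(2), the estimate \eqref{eq:B} fails.
\end{proof}

\section{Hodge theory along Teichm\"uller rays}

For non-negative functions of $t\geq0$, or of $n\in\N$, we write $a(t)\lesssim b(t)$ if for every $\epsilon>0$ there is a constant $C_\epsilon$ with $a(t)\leq C_\epsilon e^{\epsilon t}b(t)$. Thus $\theta$ is a Roth direction if and only if $\delta(t)^{-1}\lesssim1$.

\subsection{The Kontsevich--Zorich cocycle}\label{ss:KZ}
The flat coordinates of $q_t$ are $(e^{-t}x,e^ty)$. The area form and the space $H^1$ do not depend on $t$. The $L^2$ norm of a $1$-form in the metric of $q_t$ is given by
$$
\|\alpha\|_t^2=e^{2t}|\alpha_S|_0^2+e^{-2t}|\alpha_T|_0^2 .
$$
The Poincar\'e inequality of \cite[Lemma 6.9]{F02} states that
\begin{equation}\label{eq:poincare}
|v|_0\leq C\,\delta(t)^{-1}\|dv\|_t\quad\text{for $v\in H^1$ of zero average,}
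\end{equation}
where $C$ depends only on the stratum. We also use the following elementary fact.
\begin{enumerate}
\item[$(*)$] A path with non-zero holonomy, which is closed or has both ends in $\Sigma$, has $q_t$-length at least $\delta(t)$.
\end{enumerate}
Indeed, its homotopy class contains a shortest representative made of saddle connections.

The \emph{Hodge norm} $\|b\|_t$ of a class $b\in H^1(M,\C)$ is the least norm of a closed form in that class. It is attained by the harmonic form. The Kontsevich--Zorich cocycle along the ray is the identity map of $H^1(M,\C)$, measured in these norms. For both forms and classes,
\begin{equation}\label{eq:lip}
\|\cdot\|_{t'}\leq e^{|t-t'|}\,\|\cdot\|_t .
\end{equation}
The Hodge norm is compatible with the intersection form. Hence $\|b\|_t=\sup_{a\neq0}|a\wedge b|/\|a\|_t$, and the Gram determinant of a basis does not depend on $t$. Put
$$
\chi(b):=\limsup_{t\to\infty}\frac1t\log\|b\|_t,\qquad F_\lambda:=\{b\mid\chi(b)\leq\lambda\}.
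$$
The \emph{upper exponents} $-1\leq\chi_1\leq\dots\leq\chi_{2g}\leq1$ are the points where $\dim F_\lambda$ jumps, counted with multiplicity. Fix a basis $a_1,\dots,a_{2g}$ with $\chi(a_i)=\chi_i$. By Hadamard's inequality $\sum\chi_i\geq0$. The direction is \emph{regular} if $\sum\chi_i=0$.

In a regular direction, Cramer's rule and Hadamard's inequality give, uniformly in $b=\sum b^ia_i$,
\begin{equation}\label{eq:regular}
|b^i|\leq C\,\|b\|_t\prod_{j\neq i}\|a_j\|_t\lesssim e^{-\chi_it}\,\|b\|_t .
\end{equation}
So $\|b\|_t=e^{o(t)}\max_i|b^i|e^{\chi_it}$ uniformly in $b$. In particular the singular values of the cocycle are $e^{\chi_it+o(t)}$.

The next statement collects known results.

\begin{theorem}\label{thm:generic}
For every $q$, almost every $\theta$ is a regular Roth direction in which the flow is ergodic and $\chi_i=-\lambda_i=\lambda_{2g+1-i}$ for all $i$.
\end{theorem}

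\begin{proof}
Ergodicity is proved in \cite{KMS}. By \cite[Theorem 1.1]{CE}, for almost every $\theta$ the ray equidistributes for the affine probability measure of the orbit closure of $q$. So it visits a fixed compact subset of the stratum at times $t_n\to\infty$ with $t_{n+1}/t_n\to1$. Since $\log\delta$ is $1$-Lipschitz, $\theta$ is a Roth direction.

By \cite[Theorem 1.2]{CE}, for almost every $\theta$ the conclusions of the Oseledets theorem hold along the ray, with the exponents $\lambda_i$ of that measure. The norm used there is uniformly comparable to the Hodge norm at the times $t_n$. By \eqref{eq:lip} the Hodge norm has the same exponents. They are symmetric, so their sum is zero.
\end{proof}

The strict inequality $\lambda_2<1$ used in Theorem A2 is \cite[Corollary 2.2]{F02}.

\subsection{Approximate solutions}\label{ss:approx}
For $f\in L^2$ and $n\in\N$, consider the Hodge decomposition in the metric of $q_n$:
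\begin{equation}\label{eq:hodge}
f\,dx=du_n+h_n+\beta_n .
\end{equation}
Here $u_n=u_n(f)\in H^1$ has zero average, $h_n$ is harmonic and $\beta_n$ is co-exact. All three are linear in $f$. Pairing with the co-exact forms $*dv$ gives
\begin{equation}\label{eq:coexact}
\|\beta_n\|_n=\sup\Bigl\{\Bigl|\int f\,Tv\Bigr|\ :\ v\in H^1,\ \int v=0,\ \|dv\|_n\leq1\Bigr\}.
\end{equation}
We define two linear subspaces of $L^2$, according to the rate at which $f\,dx$ becomes closed or exact:
\begin{align*}
Z^s&:=\{f\mid \|\beta_n\|_n\lesssim e^{(1-s)n}\},\\
E^s&:=\{f\mid \|f\,dx-du_n\|_n\lesssim e^{(1-s)n}\}\subset Z^s .
\end{align*}

\begin{lemma}\label{lem:ZE}
If $\theta$ is regular, then $E^s$ has codimension at most $2g$ in $Z^s$.
\end{lemma}

\begin{proof}
Let $f\in Z^s$ and write $[h_n]=\sum b_n^ia_i$. By \eqref{eq:hodge}, the form $\beta_n-\beta_{n+1}$ is closed and has class $[h_{n+1}]-[h_n]$. By \eqref{eq:lip} and \eqref{eq:regular},
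$$
|b^i_{n+1}-b^i_n|\lesssim e^{-\chi_in}\,\|\beta_n-\beta_{n+1}\|_n\lesssim e^{(1-s-\chi_i)n}.
$$
If $1-s-\chi_i\geq0$, summation gives $|b_n^i|\lesssim e^{(1-s-\chi_i)n}$. Otherwise $b^i_n$ has a limit, which is linear in $f$. When that limit is zero, summing the tail gives the same bound.

So under at most $2g$ linear conditions,
$$
\|h_n\|_n\leq\sum_i|b_n^i|\,\|a_i\|_n\lesssim e^{(1-s)n},
$$
and then $f\in E^s$.
\end{proof}

\begin{lemma}\label{lem:steps}
Let $\theta$ be a Roth direction and let $0<\sigma<1$.
\begin{enumerate}
\item $H^\sigma\subset Z^\sigma$.
\item If $f\in H^1$ and $Tf\in E^\sigma$, then $f\in Z^{1+\sigma}$.
\item If $f\in E^{1+\sigma}$ and $0\leq r<\sigma$, then $u_n(f)$ converges in $H^r$ to a solution of $Su=f$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:poincare}, the functions $v$ in \eqref{eq:coexact} satisfy, uniformly in $v$,
\begin{equation}\label{eq:test}
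|v|_0\lesssim1,\qquad|Sv|_0\leq e^{-n},\qquad|Tv|_0\leq e^n .
\end{equation}
For $f\in E^s$ we have $\|d(u_{n+1}-u_n)\|_n\lesssim e^{(1-s)n}$ by \eqref{eq:lip}. The definition of $E^s$ and \eqref{eq:test} therefore give
\begin{equation}\label{eq:un}
\begin{gathered}
|f-Su_n|_0\lesssim e^{-sn},\\
|u_{n+1}-u_n|_0\lesssim e^{(1-s)n},\qquad|u_{n+1}-u_n|_1\lesssim e^{(2-s)n}.
\end{gathered}
\end{equation}

(1) Let $f\in H^\sigma$. Cutting the spectrum of $\Lambda$ at $e^n$ gives $f=f'+f''$ with $|f'|_1\leq e^{(1-\sigma)n}|f|_\sigma$ and $|f''|_0\leq e^{-\sigma n}|f|_\sigma$. By \eqref{eq:test},
$$
\Bigl|\int f\,Tv\Bigr|\leq|Tf'|_0\,|v|_0+|f''|_0\,|Tv|_0\lesssim e^{(1-\sigma)n}.
$$

(2) Let $w_n:=u_n(Tf)$. By \eqref{eq:un} we have $|Tf-Sw_n|_0\lesssim e^{-\sigma n}$. Since $\sigma<1$, summation gives $|w_n|_0\lesssim e^{(1-\sigma)n}$. Integrating by parts twice,
$$
\Bigl|\int f\,Tv\Bigr|\leq|Tf-Sw_n|_0\,|v|_0+|w_n|_0\,|Sv|_0\lesssim e^{-\sigma n}.
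$$

(3) By \eqref{eq:un} and \eqref{eq:interp}, $|u_{n+1}-u_n|_r\lesssim e^{(r-\sigma)n}$, which is summable. Also $Su_n\to f$ in $L^2$.
\end{proof}

\subsection{Lyapunov exponents of invariant distributions}
Let $V^s:=\{[\D]\mid\D\in\I^s\}\subset H^1(M,\C)$.

\begin{lemma}\label{lem:VF}
If $\theta$ is a Roth direction, then $V^s\subset F_{s-1}$ for all $s\geq0$.
\end{lemma}

\begin{proof}
Fix $t$, put $\delta=\delta(t)$, and work in the metric and coordinates of $q_t$. Let $\rho$ be the distance to $\Sigma$. The discs of radius $\delta/4$ about the points of $\Sigma$ are disjoint embedded cones. By $(*)$, each point with $\rho\geq\delta/10$ is the centre of an embedded flat open disc of radius $\delta/10$.

Let $b$ be a class with $\|b\|_t=1$, and let $h$ be its harmonic representative. The components of $h$ are harmonic functions of $L^2$ norm at most $1$. So their derivatives of order $k$ are bounded by $C_k\delta^{-k-1}$ on $\{\rho\geq\delta/10\}$. On each of the conical discs write $h=dH$, where $H$ vanishes at some point with $\rho=\delta/8$. Then $|H|\leq C$ for $\delta/10\leq\rho<\delta/4$.

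Choose a smooth function $\eta$ equal to $1$ on $[0,1/8]$ and to $0$ on $[1/5,\infty)$. The form $\alpha:=h-d(\eta(\rho/\delta)H)$ represents $b$ and vanishes for $\rho\leq\delta/8$. The derivatives of order $k$ of its components are bounded by $C_k\delta^{-k-1}$ everywhere.

Return to the coordinates of $q$. The first component is multiplied by $e^{-t}$, and each derivative costs a factor at most $e^t$. So $|\alpha_S|_k\lesssim e^{(k-1)t}$ uniformly in $b$. By \eqref{eq:interp}, $|\alpha_S|_s\lesssim e^{(s-1)t}$. For $\D\in\I^s$, formula \eqref{eq:class} now gives
$$
\|[\D]\|_t=\sup_{\|b\|_t=1}|b\wedge[\D]|\lesssim e^{(s-1)t}. \qedhere
$$
\end{proof}

Solvability of the equation gives an inequality in the opposite sense.

\begin{lemma}\label{lem:dual}
If $\theta$ has optimal loss and $0<r<\lambda<1$, then
$$
\dim V^{1+\lambda}+\dim V^{1-r}\geq2g .
$$
\end{lemma}

\begin{proof}
It suffices to show that $V^{1-r}$ contains the symplectic orthogonal of $V^{1+\lambda}$. Let $\alpha$ be a closed form with components in $\Omega$ whose class lies in that orthogonal. By \eqref{eq:class}, $\alpha_S$ is annihilated by $\I^{1+\lambda}$. So $\alpha_S=Su$ with $u\in H^r$.

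Put $\D:=\alpha_T-Tu\in H^{r-1}$. For any closed form $\beta$ with components in $\Omega$ we have $T\beta_S=S\beta_T$, and therefore
$$
\D(\beta_S)=\int(\alpha_T\beta_S+u\,S\beta_T)=\int(\beta_S\alpha_T-\beta_T\alpha_S)=[\beta]\wedge[\alpha].
$$
Taking $\beta$ exact shows that $\D\in\I^{1-r}$. The same identity then says that $[\D]=[\alpha]$.
\end{proof}

\section{Smooth solutions}

\subsection{Roth directions}\label{ss:roth}

\begin{theorem}\label{thm:suff}
Let $\theta$ be a regular Roth direction, and let $s>0$ and $r<s-1$. Then $\I^s$ has finite dimension, and every $f\in H^s$ annihilated by $\I^s$ admits a solution with $|u|_r\leq C_{r,s}|f|_s$.
\end{theorem}

\begin{proof}
A Roth direction contains no saddle connection, so $\dim\I^s<\infty$ by Lemma \ref{lem:exact}. By Lemmas \ref{lem:soft} and \ref{lem:shift}, it suffices to show that $\K^{1+\sigma,r}$ has finite codimension for $0\leq r<\sigma<1$.

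Let $f\in H^{1+\sigma}$. By Lemma \ref{lem:steps}(1), $Tf\in Z^\sigma$. By Lemma \ref{lem:ZE}, at most $2g$ linear conditions ensure that $Tf\in E^\sigma$. Then $f\in Z^{1+\sigma}$ by Lemma \ref{lem:steps}(2). At most $2g$ further conditions ensure that $f\in E^{1+\sigma}$. Then $f\in\K^{1+\sigma,r}$ by Lemma \ref{lem:steps}(3).
\end{proof}

\begin{proof}[Proof of Theorem C]
A regular Roth direction has optimal loss by Theorem \ref{thm:suff}. Conversely, let $\theta$ be a Roth direction with optimal loss. The function $\nu(\lambda):=\dim F_\lambda$ is right continuous. Combining Lemmas \ref{lem:VF} and \ref{lem:dual} and letting $r$ increase to $\lambda$, we get $\nu(\lambda)+\nu(-\lambda)\geq2g$ for $0<\lambda<1$. Hence
$$
\sum_i\chi_i=2g-\int_{-1}^1\nu(\lambda)\,d\lambda\leq0,
$$
and $\theta$ is regular.

\smallskip
Now let $q$ be a Veech surface and let $\theta$ have optimal loss. We must show that $\theta$ is a Roth direction. Up to the affine group there are finitely many directions of saddle connections, and each of them decomposes into cylinders \cite{Ve}. So every saddle connection, of length $L$ say, is parallel to a cylinder of width at least $c/L$.

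Apply Lemmas \ref{lem:soft} and \ref{lem:cyl}(1) with $r=0$ and $s=1+\epsilon$. They show that the $y$-component of the holonomy of the saddle connection has absolute value at least $c_\epsilon L^{-1-\epsilon}$. If $\ell$ is its length in $q_t$, then $L\leq e^t\ell$, so
$$
\ell\geq c_\epsilon\,e^t(e^t\ell)^{-1-\epsilon}.
$$
Thus $\delta(t)^{2+\epsilon}\geq c_\epsilon e^{-\epsilon t}$ for every $\epsilon>0$, as required.

\smallskip
For the example, let $\tau=(1+\sqrt5)/2$ and take the golden L-shaped surface. It is a Veech surface of genus two, with affine multitwists whose derivatives are
$$
R=\begin{pmatrix}1&\tau\\0&1\end{pmatrix},\qquad L=\begin{pmatrix}1&0\\\tau&1\end{pmatrix}.
$$
The affine group acts on real homology by the sum of the derivative representation $W$ and its Galois conjugate $W'$ (see \cite{Mc}). Let $B_n:=R^nL$. The traces of $B_n$ and $B_n'$ are $2+n\tau^2$ and $2+n\tau^{-2}$. Let $\kappa_n$ be the logarithm of the spectral radius of $B_n'$ divided by that of $B_n$. Then $\kappa_n<1$ and $\kappa_n\to1$, so we can fix $n$ with $\kappa_n\neq\kappa_1$.

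Consider the infinite word $B_1^{k_1}B_n^{k_2}B_1^{k_3}B_n^{k_4}\cdots$, where $k_{j+1}/(k_1+\dots+k_j)\to\infty$. Let $W_m$ be the product of its first $m$ letters. All entries of $B_1$ and $B_n$ are at least $1$, so a product of $m$ letters has norm at least $2^m$. Hence the images of the base point under the $W_m$ form a quasi-geodesic in the Teichm\"uller disc, which is a hyperbolic plane. They stay at bounded distance from a geodesic ray issuing from the base point. This ray defines a direction $\theta$ with $\inf\delta(t)>0$.

At the time $t_m=\log\|W_m\|$, the singular values of the cocycle are comparable to $\|W_m\|^{\pm1}$ and $\|W_m'\|^{\pm1}$, by \eqref{eq:lip}. At the end of each block, that block dominates the product. So $t_m^{-1}\log\|W_m'\|$ accumulates at both $\kappa_1$ and $\kappa_n$. The second singular value has no exact exponential rate, so $\theta$ is not regular. By the first part of the theorem it does not have optimal loss.
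\end{proof}

\subsection{H\"older regularity}
In a Roth direction, a short transversal is a side of a long embedded flow box. This converts Sobolev bounds into uniform bounds with arbitrarily small loss.

\begin{theorem}\label{thm:holder}
Let $\theta$ be a Roth direction and let $0\leq r'<r$. If $u\in H^r$ and $f=Su\in H^{r+1}$, then $u\in C^{r'}$ and
$$
\|u\|_{C^{r'}}\leq C\,(|u|_r+|f|_{r+1}).
$$
\end{theorem}

\begin{proof}
Adjusting $r$ and $r'$ and passing to derivatives of $u$, we may assume that $0<r'<r<1$. Normalize $|u|_r+|f|_{r+1}=1$. Take the representative of $u$ which is absolutely continuous along almost every orbit of $S$.

Let $\Phi_h$ be composition with the time $h$ map of the flow of $T$. It is an isometry of every $L^p$. Put
$$
\Delta_h:=\Phi_h-I,\qquad A_h:=\frac1h\int_0^h\Phi_y\,dy .
$$
On $H^1$ we have $\Delta_h=hA_hT$. By interpolation between $L^2$ and $H^1$,
\begin{equation}\label{eq:diff}
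|\Delta_h^2u|_0\leq Ch^r,\qquad|\Delta_h^2f|_0\leq h\,|\Delta_hTf|_0\leq Ch^{1+r}.
\end{equation}

\emph{Step 1: flow boxes.} Let $\epsilon:=(r-r')/2$ and choose $c>0$ with $\delta(t)\geq ce^{-\epsilon t}$. For $0<h\leq h_0:=c/30$, define $t\geq0$ by $30h=ce^{-(1+\epsilon)t}$, and put $\ell:=3he^{2t}$. Then $\ell h\geq c'h^{2\epsilon}$. An $\ell\times3h$ rectangle of $q$ is a square of $q_t$ with side at most $\delta(t)/10$.

Let $J$ be an orbit segment of $T$ of length $3h$ which avoids $\Sigma$. Flow it along $S$ for time $\ell$, forwards and backwards. If it met $\Sigma$ on both sides, we would get a path from $\Sigma$ to $\Sigma$ with non-zero holonomy and $q_t$-length at most $3\delta(t)/10$. This contradicts $(*)$. So $J$ is a side of an $\ell\times3h$ rectangle without singular points. The rectangle is embedded, again by $(*)$.

Use coordinates on this rectangle in which $J=\{0\}\times[0,3h]$. For $j\in\{0,1,2\}$, the function $F(x):=A_h\Delta_h^ju(x,0)$ has derivative $A_h\Delta^j_hf(x,0)$. Since $|F(0)|\leq\ell^{-1}\int|F|+\int|F'|$ and the rectangle is embedded, we obtain
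\begin{equation}\label{eq:box}
\|A_h\Delta_h^ju\|_\infty\leq\frac1{\ell h}\,\|\Delta_h^ju\|_{L^1}+\frac1h\,\|\Delta_h^jf\|_{L^1}.
\end{equation}
In particular $\|A_h\Delta_h^2u\|_\infty\leq Ch^{r'}$, by \eqref{eq:diff}.

\emph{Step 2: regularity along $T$.} We have the identities
\begin{align*}
A_{2h}\Delta_{2h}&=2A_h\Delta_h+\tfrac12(\Phi_h+3I)A_h\Delta_h^2,\\
A_{2h}&=A_h+\tfrac12A_h\Delta_h .
\end{align*}
Let $m(h):=\|A_h\Delta_hu\|_\infty$. By \eqref{eq:box}, $m$ is bounded on $[h_0/2,h_0]$. The first identity gives $m(h)\leq\frac12m(2h)+Ch^{r'}$. Since $r'<1$, iteration gives $m(h)\leq Ch^{r'}$.

As $A_hu\to u$ in $L^2$, summing the second identity over the scales $2^{-j}h$ gives $\|u-A_hu\|_\infty\leq Ch^{r'}$. Together with \eqref{eq:box} for $j=0$, this yields
$$
\|u\|_\infty\leq C,\qquad\|\Delta_hu\|_\infty\leq m(h)+2\|u-A_hu\|_\infty\leq Ch^{r'} .
$$

\emph{Step 3: regularity along $S$.} Let $p$ and $p'$ be the ends of a regular orbit segment of $S$ of length $h\leq h_0$. As in Step 1, now with $t=0$, this segment is a side of an embedded square $B$ without singular points. Averaging the equation $Su=f$ over $B$ and using Step 2 gives, for almost every $p$,
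$$
|u(p')-u(p)|\leq Ch^{r'}+\frac1h\int_B|f|\leq Ch^{r'} .
$$
The last step uses H\"older's inequality and the embedding $H^1\subset L^{2/(1-r')}$.

By Steps 2 and 3, $u$ agrees almost everywhere with a continuous function on $M\setminus\Sigma$ which is uniformly $r'$-H\"older along regular orbit segments of $S$ and $T$. Two points at a small distance $d$ can be joined by a bounded number of such segments, each of length at most $Cd$, going around a cone point if necessary. So $u$ is $r'$-H\"older and extends to $M$.
\end{proof}

\subsection{Almost all directions}\label{ss:ae}
From now on $\theta$ satisfies the conclusions of Theorem \ref{thm:generic}. By ergodicity, $\I^s$ consists of the constants for $s\leq0$.

\begin{proof}[Proof of Theorem A1]
For $s>0$, part (1) is Theorem \ref{thm:suff}. Let $s\leq0$ and $r<s-1$, so that $0\leq-s<-r-1$. For $v\in\Omega$ of zero average, the $L^2$ solutions of $Su=Sv$ differ from $v$ by constants. So Theorem \ref{thm:suff} gives $|v|_{-s}\leq C|Sv|_{-r}$. If $f\in H^s$ and $f(1)=0$, the functional $Sv\mapsto-f(v)$ on $S\Omega$ is therefore bounded by $C|f|_s|Sv|_{-r}$. A Hahn--Banach extension to $H^{-r}$ is the required solution.

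For (2), apply (1) with an order in $(r,s-1)$, and then Theorem \ref{thm:holder}.

For (3), remove a further null set so that \eqref{eq:goodcyl} holds with $\psi=1$. If (3) failed for some $s$, then $\K^{s,s-1}$ would have finite codimension. Lemma \ref{lem:soft} would give \eqref{eq:apriori} with $r=s-1$. Then Lemma \ref{lem:cyl}(1) would contradict \eqref{eq:goodcyl}.
\end{proof}

\begin{proof}[Proof of Theorem A2]
Write $\I^{s+}:=\bigcap_{s'>s}\I^{s'}$. By finite dimensionality, $\I^{s+}=\I^{s'}$ for all $s'>s$ close enough to $s$. Since $\|[dy]\|_t=e^{-t}$, we may take $a_1=[dy]$. For $i<2g$ we have $\chi_i<1$, so $|[dy]\wedge a_i|\leq e^{-t}\|a_i\|_t\to0$. Hence $a_1,\dots,a_{2g-1}$ span the symplectic orthogonal of $[dy]$.

Let $0<r<\lambda<1$ be such that $[r,\lambda]$ contains no exponent. By the symmetry of the spectrum, $\dim F_\lambda+\dim F_{-r}=2g$. Lemmas \ref{lem:VF} and \ref{lem:dual} then force $V^{1+\lambda}=F_\lambda$ and $V^{1-r}=F_{-r}$. Thus $V^s=F_{s-1}$ for all but finitely many $s\in(0,2)$. So for $2\leq i\leq2g-1$ we can choose
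$$
\D_i\in\I^{(1-\lambda_i)+}\quad\text{with}\quad[\D_i]=a_i .
$$
Then $T^j\D_i\in\I^{s+}$ whenever $j+1-\lambda_i\leq s$.

Suppose that a finite sum $\sum c_{ij}T^j\D_i$ is constant. Taking classes and using \eqref{eq:classes}, we see that the constant and all $c_{i0}$ vanish. By Lemma \ref{lem:exact}, the sum $\sum_{j\geq1}c_{ij}T^{j-1}\D_i$ is then constant. By induction all coefficients vanish. This proves linear independence.

We prove that these distributions span $\I^{s+}$ by induction on the integer part of $s$. Let $\D\in\I^{s+}$. By Lemma \ref{lem:VF} and \eqref{eq:classes}, $[\D]$ is a combination of those $a_i$ with $i<2g$ and $1-\lambda_i\leq s$. Subtracting the corresponding combination of $1$ and the $\D_i$, we may assume that $[\D]=0$. If $s<1$, then $\D\in\I^1$, and Lemma \ref{lem:exact} gives $\D=T\D'$ with $\D'\in\I^0$. So $\D=0$. If $s\geq1$, the same lemma gives $\D=T\D'$ with $\D'\in\I^{(s-1)+}$, and the induction hypothesis applies to $\D'$.
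\end{proof}

We end with the consequence for interval exchanges.

\begin{corollary}
For every $q$ and almost every $\theta$ the following holds. Let $J\subset M\setminus\Sigma$ be a compact embedded segment orthogonal to the flow, with first return map $\mathcal R$, and let $0\leq r<s-1$. Consider the functions on $J$ which are of class $C^s$ on the closure of each continuity interval of $\mathcal R$. Those of the form $u\circ \mathcal R-u$, with $u\in C^r(J)$, form a subspace of finite codimension.
\end{corollary}

\begin{proof}
Under finitely many conditions, such a function $\varphi$ has vanishing jets of order $[s]$ at the ends of all continuity intervals. Let $[0,x_0]\times J$ be an embedded flow box, and let $\eta\in C_0^\infty(0,x_0)$ have integral $1$. The function $f=\eta(x)\varphi(y)$, extended by zero, is of class $C^s$ with compact support in $M\setminus\Sigma$. So $f\in H^{s'}$ for some $s'\in(r+1,s)$. By Theorem A1, under finitely many further conditions $f=Su$ with $u\in C^r_q(M)$. Integrating along first return orbits gives $\varphi=u\circ\mathcal R-u$ on $J$.
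\end{proof}

\end{document}
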